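\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\pnest}{\sqsubsetneq}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\simp}{\partial_{\Delta}}
\newcommand{\inbox}[1]{\begin{center}\framebox{\begin{minipage}{.95\textwidth}#1\end{minipage}}\end{center}}

\begin{document}

\title{Global cubical models for hierarchically hyperbolic spaces}
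\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hierarchically hyperbolic space is quasi-median quasi-isometric to a finite dimensional CAT(0) cube complex if and only if it has finite asymptotic dimension. No colorability, properness, or group action is assumed. The same condition is necessary and sufficient for the cubical models of Behrstock-Hagen-Sisto and Durham to exist with constants independent of the number of points being modeled.

We further prove that the simplicial boundary of our model is isomorphic to the entire hierarchical boundary, and that the model can be made uniformly locally finite when the space has bounded geometry. In particular, every hierarchically hyperbolic group is quasi-median quasi-isometric to a uniformly locally finite CAT(0) cube complex. This answers a question of Petyt about mapping class groups and colorable hierarchically hyperbolic groups.
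\end{abstract}

\maketitle

\section{Introduction}

Many recent results about mapping class groups, and about hierarchically hyperbolic spaces (HHSes) in general, come from comparing them with CAT(0) cube complexes. The basic tool is a theorem of Behrstock-Hagen-Sisto \cite{BHS21}: the hierarchical hull of a finite set of points is quasi-median quasi-isometric to a CAT(0) cube complex (see also Bowditch \cite{Bow18}). Durham \cite{Dur23}, following work with Zalloum \cite{DZ22}, extended this to finite sets containing hierarchy rays and boundary points of a proper HHS. He also identified the simplicial boundary of the model with the hierarchical boundary of the hull.

These models are local. Each finite set has its own complex, and the constants depend on the size of the set. Petyt \cite{Pet21} built a single model for the whole space when it is a \emph{colorable} hierarchically hyperbolic group, but not every hierarchically hyperbolic group is colorable \cite{Hag23}. In this article we determine exactly when the dependence on the finite set can be removed:

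\inbox{\begin{thmi}\label{thmi:main}
For any HHS $(\X,\mathfrak S)$, the following are equivalent:
\begin{enumerate}
\item $\X$ has finite asymptotic dimension.
\item The hyperbolic spaces $\{\C(U)\}_{U\in\mathfrak S}$ have uniformly finite asymptotic dimension.
\item $\X$ is quasi-median quasi-isometric to a finite dimensional CAT(0) cube complex.
\item There exists $L$ so that the hierarchical hull of every finite subset of $\X$ is $L$-quasi-median $(L,L)$-quasi-isometric to a CAT(0) cube complex of dimension at most $L$.
\end{enumerate}
\end{thmi}}

\subsection{Hulls and infinity}

The complex in (3) models all hulls, and all of the boundary, at once.

\inbox{\begin{thmi}\label{thmi:hulls}
Let $\X$ be an HHS of finite asymptotic dimension. There is a quasi-median quasi-isometry $\Phi:\X\to\Q$ to a finite dimensional CAT(0) cube complex with the following properties. Let $Y\subset\X$ be nonempty and $k$-hierarchically quasiconvex, and let $\Q_Y$ be the cubical convex hull of $\Phi(Y)$.
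\begin{enumerate}
\item $\Phi:Y\to\Q_Y$ is an $L$-quasi-median $(L,L)$-quasi-isometry, where $L=L(\X,k)$.
\item There is a simplicial isomorphism $\simp\Q\to\partial\X$ from the simplicial boundary to the hierarchical boundary, and it takes $\simp\Q_Y$ onto $\partial Y$. Both $\simp\Q$ and $\simp\Q_Y$ are fully visible.
\item Suppose a combinatorial geodesic ray $\gamma$ represents the simplex $\Sigma$ of $\partial\X$ under this isomorphism, and $\Phi(x_n)$ stays at bounded distance from $\gamma(n)$. Then $\xi\in\partial\C(U)$ is a vertex of $\Sigma$ if and only if $\pi_U(x_n)\to\xi$.
\end{enumerate}
\end{thmi}}

\begin{remark}
We compare these statements with the main theorem of \cite{Dur23}.
\begin{enumerate}
\item The hull of any subset of $\X$ is $k$-hierarchically quasiconvex with $k$ independent of the subset \cite[Lemma 6.2]{BHS19}, as are hulls of rays and boundary points \cite[Section 6]{Dur23}. So Theorem \ref{thmi:hulls} gives models for these hulls, and their boundaries, with no dependence on the number of points. The set may be infinite and $\X$ need not be proper.
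\item By Theorem \ref{thmi:main}, the hypothesis on asymptotic dimension is necessary. It does not follow from properness: attach a ball of radius $n$ in $\mathbb H^n$ to the $n$th vertex of a ray. For such spaces, the dependence on the number of points in \cite{BHS21,Dur23} cannot be removed.
\item The local models have dimension at most the rank of $\X$. A global model must have dimension at least the asymptotic dimension of $\X$ \cite{Wri12}, which can be larger. We do not attempt to optimize our bound.
\item The map $\Phi$ is not equivariant. It cannot be in general, since there are infinite hyperbolic groups with property (T). As in \cite{Dur23}, the boundary statement is simplicial and involves no other topology.
\end{enumerate}
\end{remark}

\subsection{Local finiteness}

We say $\X$ has \emph{bounded geometry} if it is quasi-isometric to a graph of bounded valence. Such an HHS has finite asymptotic dimension \cite{BHS17}; this also follows from our proof.

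\inbox{\begin{thmi}\label{thmi:lf}
If $\X$ is an HHS of bounded geometry, then the complex $\Q$ in Theorem \ref{thmi:hulls} can be chosen to be uniformly locally finite.
\end{thmi}
\begin{cori}
Every hierarchically hyperbolic group is quasi-median quasi-isometric to a uniformly locally finite CAT(0) cube complex whose simplicial boundary is isomorphic to the hierarchical boundary of the group.
\end{cori}}

Petyt \cite[Introduction]{Pet21} asked whether mapping class groups, and more generally colorable hierarchically hyperbolic groups, have uniformly locally finite models. The corollary answers both questions positively.

\subsection{Stable projections}

The natural way to cubulate $\X$ is to choose walls in each $\C(U)$ and pull them back by $\pi_U$. The difficulty is that $\pi_U$ is only coarsely meaningful. A path from a basepoint $o$ to $x$ can make progress in arbitrarily many domains, and a neighbor of $x$ might be separated from $x$ by a wall in every one of them. Our main technical result removes this effect. Here $E$ is the hierarchy constant.

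\inbox{\begin{thmi}[Stable projections]\label{thmi:stable}
Let $\X$ be an HHS of finite asymptotic dimension and $o\in\X$. There exist $N$ and maps $\sigma_U:\X\to\C(U)$ within distance $E$ of $\pi_U$ so that, for every nonempty $A\subset\X$, at most $N$ domains $U$ satisfy both of the following:
\begin{itemize}
\item $d_U(o,x)\geq 3E$ for all $x\in A$;
\item $\sigma_U$ is not constant on $A$.
\end{itemize}
\end{thmi}}

The maps are defined from the top of the nesting order down. Once $x$ has passed $\rho^U_W$ in some larger domain $W$, it lies behind a wall of $W$ based just beyond $\rho^U_W$. That wall coarsely determines $\pi_U(x)$, and we let it determine $\sigma_U(x)$ exactly. It is important that $A$ is an arbitrary set. Pairs of points give the quasi-isometry and the median property, half-spaces give the dimension bound and local finiteness, and neighborhoods of boundary points give the boundary isomorphism.

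\subsection{Related results}

The closest earlier work is Petyt's \cite{Pet21}, which builds on Hagen-Petyt \cite{HP22}. Besides colorable groups, it treats Teichm\"uller spaces, and it proves the equivalence of (1) and (3) in Theorem \ref{thmi:main} for Gromov hyperbolic spaces. It remains the global theorem quoted in recent work such as \cite{AH26}, and global models for many Coxeter groups were recently obtained by way of colorability \cite{CCT26}. Locally finite models for hyperbolic groups are due to Haglund-Wise \cite{HW12}. The implication (2)$\Rightarrow$(1) is due to Behrstock-Hagen-Sisto \cite{BHS17}, who also proved (2) for uniformly proper HHSes. The boundary isomorphism for cube complexes with factor systems is \cite[Theorem 10.1]{DHS17}.

Several ingredients adapt known ideas. Lemma \ref{lem:spread} is a form of Durham's strong passing-up \cite[Section 4]{Dur23}. Proposition \ref{prop:asdim} is a ``tight geodesics'' argument in the spirit of \cite{BF08,BHS17}. Section \ref{sec:shadows} adapts the nested coverings of Lang-Schlichenmaier \cite{LS05}; compare \cite{BDS07,Pet21}. Perturbing projections to make them agree exactly goes back to \cite{BBF15,BBFS19} and was used for cubical models in \cite{DMS23}; those constructions need pairwise transverse families of domains, which is where colorability enters. Our coarse surjectivity and hull arguments are versions of median arguments of Bowditch and Fioravanti; see \cite{Bow18} and \cite[Proposition 2.12]{HP22}.

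\subsection{Outline of the paper}

Section \ref{sec:background} fixes notation. Section \ref{sec:accounting} proves a passing-up lemma and transfers finite asymptotic dimension from $\X$ to the $\C(U)$. Section \ref{sec:shadows} builds walls in each $\C(U)$, and Section \ref{sec:stable} proves Theorem \ref{thmi:stable}. In Section \ref{sec:Q} we build $\Q$ and prove Theorem \ref{thmi:main}. Section \ref{sec:lf} treats local finiteness and Section \ref{sec:boundary} treats boundaries.

\section{Background on hierarchically hyperbolic spaces and cube complexes}\label{sec:background}

In this section, we list the facts that we use.

\subsection{Basic HHS facts}

Our reference is \cite{BHS19}. An HHS is a quasigeodesic space $\X$ with a set $\mathfrak S$ of \emph{domains}, geodesic hyperbolic spaces $\C(U)$, and projections $\pi_U:\X\to\C(U)$. Two distinct domains are nested ($\pnest$), orthogonal ($\perp$), or transverse ($\pitchfork$), and there is a unique maximal domain $S$. When $V\pnest U$ or $V\pitchfork U$, there is a relative projection $\rho^V_U$ in $\C(U)$. The \emph{level} of $U$ is the greatest length of a nested chain with largest element $U$.

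As in \cite{Dur23}, all HHSes are normalized, meaning that the $\pi_U$ are uniformly coarsely surjective. Up to quasi-isometry we may take $\X$ to be the vertex set of a connected graph, of bounded valence if $\X$ has bounded geometry. We take $\pi_U(x)$ and $\rho^V_U$ to be points, and write $d_U(x,y)=d(\pi_U(x),\pi_U(y))$. There is a constant $E\geq1$ for which the following hold.

\begin{enumerate}
\item[(H1)] (Hyperbolicity) The map from a geodesic triangle in $\C(U)$ to its comparison tripod has fibers of diameter at most $E$. Gromov products on $\C(U)\cup\partial\C(U)$ satisfy $(a|c)\geq\min\{(a|b),(b|c)\}-E$.
\item[(H2)] (Projections) Each $\pi_U$ is $E$-Lipschitz with $E$-dense image.
\item[(H3)] (Complexity) Levels are at most $E$. The \emph{rank}, i.e., the largest size of a pairwise orthogonal set, is at most $E$. No domain is nested in two orthogonal domains.
\item[(H4)] (Consistency) If $U\pitchfork V$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\leq E$ for all $x$. If $V\pnest V'\pnest U$, then $d(\rho^V_U,\rho^{V'}_U)\leq E$.
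\item[(H5)] (Bounded geodesic image) If $V\pnest U$ and $d_V(x,y)\geq E$, then every geodesic from $\pi_U(x)$ to $\pi_U(y)$ passes within $E$ of $\rho^V_U$.
\item[(H6)] (Large links) Given $W,x,y$, there are at most $Ed_W(x,y)+E$ domains $T\pnest W$ so that each $V\pnest W$ with $d_V(x,y)\geq E$ satisfies $V\sqsubseteq T$ for one of them.
\item[(H7)] (Distance formula \cite[Theorem 4.5]{BHS19}) For $s\geq E$, the distance $d(x,y)$ agrees, up to multiplicative and additive errors depending on $s$, with the sum of those $d_U(x,y)$ which are at least $s$. In particular, finitely many $U$ have $d_U(x,y)\geq E$, and a bound on all the $d_U(x,y)$ bounds $d(x,y)$.
\item[(H8)] (Medians \cite[Section 7]{BHS19}) The coarse median $\mu(x,y,z)$ projects within $E$ of every geodesic joining two of $\pi_U(x),\pi_U(y),\pi_U(z)$.
\item[(H9)] (Realization) Given pairwise orthogonal $U_i$ and $a_i\in\C(U_i)$, some $x$ has $d_{U_i}(x,a_i)\leq E$ for all $i$. For each $U$ there is a map $x\mapsto x^U$ of $\X$, with $d_V(x^U,x)\leq E$ for $V\sqsubseteq U$ and $d_V(x^U,y^U)\leq E$ for all other $V$. This is the map to a fixed copy of the factor $\mathbf F_U$ of the standard product region \cite[Construction 5.10]{BHS19}.
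\end{enumerate}

A subset $Y$ is \emph{$k$-hierarchically quasiconvex} if each $\pi_U(Y)$ is $k(0)$-quasiconvex, and $d(x,Y)\leq k(\kappa)$ whenever $d_U(x,Y)\leq\kappa$ for all $U$. The \emph{hierarchical hull} of a set consists of the points whose projections are all within a fixed large constant of the hyperbolic hulls of its projections. A map is \emph{quasi-median} if it commutes with medians up to bounded error.

The \emph{hierarchical boundary} $\partial\X$ \cite{DHS17} is the simplicial complex with vertex set $\bigsqcup_U\partial\C(U)$, in which a finite set of vertices spans a simplex when their domains are pairwise orthogonal. For $Y$ as above, $\partial Y$ is the full subcomplex spanned by the limit points of the sets $\pi_U(Y)$.

\subsection{Heights}

Fix $o\in\X$ and use $\pi_U(o)$ as the basepoint of $\C(U)$. For $a\in\C(U)$, its \emph{height} $|a|$ is its distance from the basepoint. We fix a geodesic $t\mapsto a(t)$ from the basepoint to $a$. By (H1),
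\begin{equation}\label{eq:thin}
d(a(t),b(t))\leq E\quad\text{whenever } t\leq(a|b).
\end{equation}
For $x,y\in\X$ we write $|x|_U=|\pi_U(x)|$ and $(x|y)_U=(\pi_U(x)|\pi_U(y))$.

\begin{lemma}\label{lem:bgi}
Let $V\pnest U$ and $r=|\rho^V_U|$.
\begin{enumerate}
\item If $(x|y)_U>r+E$, then $d_V(x,y)<E$.
\item If $|x|_U,|y|_U<r-2E$, then $d_V(x,y)<E$.
\item If $|x|_V\geq E$, then $|x|_U\geq(\pi_U(x)|\rho^V_U)\geq r-E$. If also $|y|_V\geq E$, then $(x|y)_U\geq r-2E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Points on a geodesic from $a$ to $b$ have height between $(a|b)$ and $\max\{|a|,|b|\}+E$, so (H5) gives (1) and (2). If $w$ is within $E$ of a geodesic from the basepoint to $a$, then $(a|w)\geq|w|-E$. So (H5) and (H1) give (3).
\end{proof}

\subsection{Asymptotic dimension}

An \emph{$(n,\ell)$-partition} of a metric space is a partition into uniformly bounded pieces so that each set of diameter at most $\ell$ meets at most $n$ pieces. A space has finite asymptotic dimension if, for some $n$, it has an $(n,\ell)$-partition for every $\ell$. A family of spaces has this property \emph{uniformly} if $n$, and the bound on the pieces for each $\ell$, can be chosen independently of the space. Wright \cite{Wri12} proved that a CAT(0) cube complex of dimension $D$ has asymptotic dimension at most $D$.

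\subsection{Cube complexes}

We identify a CAT(0) cube complex with its vertex set and use the combinatorial metric. The median is given by majority vote on half-spaces, and is $1$-Lipschitz in each variable. The hyperplanes adjacent to a vertex $w$ which separate it from a given vertex $u\neq w$ form a nonempty, pairwise crossing set.

A set $H$ \emph{cuts} $A$ if $A$ meets both $H$ and its complement, and \emph{separates} $a$ from $b$ if it cuts $\{a,b\}$. Two bipartitions \emph{cross} if all four intersections of their sides are nonempty. We use Sageev's construction \cite{Sag95,Nic04,CN05} in the following form. Consider a set of bipartitions of $\X$, finitely many of which separate any two points. A vertex is a choice of one side of each bipartition, so that the chosen sides pairwise intersect and all but finitely many contain $o$. These vertices span a CAT(0) cube complex. Its hyperplanes correspond to the bipartitions, with the same crossing and nesting relations, and its dimension is the largest size of a pairwise crossing family.

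\section{Passing-up and asymptotic dimension}\label{sec:accounting}

In this section, we prove the counting lemma used throughout the paper, and apply it to prove that (1) implies (2) in Theorem \ref{thmi:main}.

\begin{lemma}[Spreading]\label{lem:spread}
For each $s>0$ there exists $P(s)$ with the following property. Let $x\in\X$ and $W\in\mathfrak S$, and let $\V$ be a set of more than $P(s)$ domains $V\sqsubseteq W$ with $|x|_V\geq3E$. Then there exist $W'\sqsubseteq W$ and $V_1,V_2,V_3\in\V$, properly nested in $W'$, with
$$|\rho^{V_2}_{W'}|\geq|\rho^{V_1}_{W'}|+s\qquad\text{and}\qquad|\rho^{V_3}_{W'}|\geq|\rho^{V_2}_{W'}|+s.$$
\end{lemma}

\begin{proof}
We induct on the level of $W$. If $W$ is minimal, then $\#\V\leq1$. In general, suppose that $W'=W$ does not work. Then the finitely many heights $|\rho^V_W|$, for $V\in\V-\{W\}$, are covered by two intervals of length $s$. Let $\V'$ consist of at least half of these domains, with heights in one interval $[t,t+s]$, where $t$ is one of the heights. Put $a=\pi_W(x)$, so that $|a|\geq t-E$ by Lemma \ref{lem:bgi}(3).

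If $t\leq4E$ let $y=o$, and otherwise let $y$ project within $E$ of $a(t-4E)$. If $|a|\leq t+s+3E$ let $z=x$, and otherwise let $z$ project within $E$ of $a(t+s+3E)$. Then $d_W(y,z)\leq s+9E$. For $V\in\V'$, Lemma \ref{lem:bgi} gives $d_V(o,y)<E$ and $d_V(x,z)<E$, so $d_V(y,z)\geq E$. By (H6), some $T\pnest W$ contains at least a fraction $1/(E(s+9E)+E)$ of $\V'$. If $\V$ is large enough, the inductive hypothesis applies to these domains, with $T$ in place of $W$ and the original point $x$.
\end{proof}

Only one scale of $\X$ is needed in the next statement. In particular, it applies to any graph of bounded valence, using the partition into points.

\begin{proposition}\label{prop:asdim}
There exists $R_0$ so that if $\X$ has an $(n,R_0)$-partition for some $n$, then the spaces $\C(U)$ have uniformly finite asymptotic dimension.
\end{proposition}

\begin{proof}
Using (H7), choose $R_0$ so that $d(x,y)\leq R_0$ whenever $d_V(x,y)\leq17E$ for all $V$. Let the pieces of the partition of $\X$ have diameter at most $b$. Fix $U$ and $\ell\geq6E$. We partition $\C(U)$ by assigning labels to its points.

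All points of height less than $2\ell$ get the same label. For any other point $a$, let $t$ be the multiple of $\ell$ with $t+2\ell\leq|a|<t+3\ell$. Choose $x_a,y_a\in\X$ projecting within $E$ of $a$ and $a(t)$, respectively.
\begin{itemize}
\item Suppose some $V\pnest U$ has $|x_a|_V\geq4E$ and $|\rho^V_U|\in[t-4E,t+4E]$. Enlarge $V$ until it is maximal subject to $V\pnest U$ and $|x_a|_V\geq4E$. Now $|\rho^V_U|\in[t-5E,t+5E]$ by (H4). Label $a$ by $(t,V)$.
\item Otherwise, label $a$ by $(t,B)$, where $B$ is the piece of $\X$ containing $g_a=\mu(o,x_a,y_a)^U$.
\end{itemize}
In the first case, $(a|\rho^V_U)\geq t-7E$ by Lemma \ref{lem:bgi}(3). In the second case, (H8) and (H9) give $d_U(g_a,a(t))\leq8E$. It follows that points with the same label are at distance at most $6\ell+Eb+16E$.

A set of diameter at most $\ell$ involves at most two values of $t$, counting the central label as one value. So it suffices to bound the number of labels on a set $Z$ of diameter at most $\ell$ whose points share the same $t$. For $a,a'\in Z$ we have $(x_a|x_{a'})_U\geq t+7E$, and hence
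\begin{equation}\label{eq:same}
d_V(x_a,x_{a'})<E\quad\text{whenever }V\pnest U\text{ and }|\rho^V_U|\leq t+5E.
\end{equation}

\underline{Labels $(t,V)$}: Fix $a_0\in Z$. By \eqref{eq:same}, every such label has $|x_{a_0}|_V\geq3E$. If there are more than $P(6E)$ of them, Lemma \ref{lem:spread} gives $W'\sqsubseteq U$ and labels $V_1,V_3\pnest W'$ with $|\rho^{V_3}_{W'}|\geq|\rho^{V_1}_{W'}|+12E$. The corresponding heights in $\C(U)$ differ by at most $10E$, so $W'\neq U$. If $V_3$ labels $a$, then $|x_a|_{W'}\geq11E$ by Lemma \ref{lem:bgi}(3), contradicting the maximality of $V_3$.

\underline{Labels $(t,B)$}: Let $a,a'\in Z$ have labels of this kind. We have $d_U(g_a,g_{a'})\leq17E$ by \eqref{eq:thin}, and $d_V(g_a,g_{a'})\leq E$ for $V\not\sqsubseteq U$. Now let $V\pnest U$ and $r=|\rho^V_U|$.
\begin{itemize}
\item If $r<t-4E$, then $d_V(x_a,y_a)<E$ by Lemma \ref{lem:bgi}(1), so $d_V(g_a,x_a)\leq3E$.
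\item If $r>t+4E$, then $|y_a|_V<E$ by Lemma \ref{lem:bgi}(2), so $|g_a|_V\leq3E$.
\item Otherwise $|x_a|_V<4E$, so $|g_a|_V\leq6E$.
\end{itemize}
The same holds for $a'$, so with \eqref{eq:same} we get $d_V(g_a,g_{a'})\leq12E$ in all three cases. Thus $d(g_a,g_{a'})\leq R_0$, and there are at most $n$ labels of this kind.

We have built a $(2n+2P(6E),\ell)$-partition whose pieces are bounded independently of $U$.
\end{proof}

\section{Shadows in hyperbolic spaces}\label{sec:shadows}

From now on, we assume that the $\C(U)$ have uniformly finite asymptotic dimension. In this section, we construct the sets which will serve as half-spaces in each $\C(U)$.

\begin{proposition}\label{prop:shadows}
There exist $m\in\mathbb N$ and $M\geq20E$ so that each $\C(U)$ has an indexed family of subsets, called \emph{shadows}, with the following properties. Each shadow $H$ has one of $m$ colors and a height $h(H)\in\{M,2M,\dots\}$.
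\begin{enumerate}
\item If $a,b\in H$, then $|a|\geq h(H)$ and $(a|b)\geq h(H)-M+20E$.
\item If $h\in\{M,2M,\dots\}$ and $|a|\geq h$, then $a$ lies in a shadow of height $h$.
\item A set of diameter at most $4E$ meets at most $m$ shadows of each height.
\item Shadows of the same color are nested or disjoint.
\item If $(a|b)\geq t$ for all $a,b\in A$, then at most $m$ shadows of height at most $t$ cut $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $m$ so that every $\C(U)$ has an $(m,20Em)$-partition, with pieces bounded independently of $U$. Let $\Lambda_j(a)$ be the set of pieces meeting the closed ball of radius $10Ej$ about $a$. There is a least $j<m$ with $\Lambda_j(a)=\Lambda_{j+1}(a)$, which we call the color of $a$. Put two points in the same class if they have the same color $j$ and the same set $\Lambda_j$. The classes have diameter at most some uniform $b$. If $a,a'$ have color $j$ and $d(a,a')\leq10E$, then $\Lambda_j(a')\subset\Lambda_{j+1}(a)=\Lambda_j(a)$ and vice versa. So points in distinct classes of the same color are more than $10E$ apart.

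Set $M=b+23E$. A \emph{cluster} of height $kM$, for $k\geq1$, is a nonempty intersection of a class with the sphere of radius $kM$ about the basepoint. For such a cluster $B$, put
$$S(B)=\{a:|a|\geq kM,\ a(kM)\in B\},\qquad S^+(B)=\{a:|a|\geq kM,\ d(a(kM),B)\leq3E\}.$$
Any two points of $S^+(B)$ have Gromov product at least $kM-b-3E=kM-M+20E$. The sets $S^+(B)$ of a given color and height are disjoint.

Define $H_k=S(B)$. For $j\geq k$, obtain $H_{j+1}$ from $H_j$ by adding every set $S^+(B')$ which meets $H_j$, where $B'$ has height $(j+1)M$ and the same color as $B$. The shadow of $B$ is $H(B)=\bigcup_jH_j$, with the color and height of $B$. Item (2) is clear.

We claim that each $a\in H(B)-H_j$ has a point $a_j\in H_j$ with $(a|a_j)\geq jM+19E$. We use downward induction on $j$. Let $a_{j+1}=a$ if $a\in H_{j+1}$, and otherwise take $a_{j+1}$ from the inductive hypothesis. Either way $(a|a_{j+1})\geq(j+1)M$. If $a_{j+1}\in H_j$, we are done. If not, it lies in a set $S^+(B')$ of height $(j+1)M$ which meets $H_j$ in a point $a_j$. Then $(a_{j+1}|a_j)\geq jM+20E$, and (H1) proves the claim. Consequently:
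\begin{equation}\label{eq:approx}
\text{if $a\in H(B)$, $j\geq k$, and $|a|\geq jM$, then some $a_j\in H_j$ has $(a|a_j)\geq jM$.}
\end{equation}

Taking $j=k$ and using \eqref{eq:thin}, every $a\in H(B)$ has $d(a(kM),B)\leq E$. So $H(B)\subset S^+(B)$, which gives (1). Suppose two shadows $H(B),H(B')$ of the same color and height $kM$ contain points $a,a'$ with $(a|a')\geq kM-2E$. Then $d(a(kM),a'(kM))\leq5E$, so $d(B,B')\leq7E$ and $B=B'$. This gives (3).

Finally, let $B\neq B'$ have the same color and heights $kM\leq jM$. Suppose that $a\in H(B)$ and $a'\in H(B')$ satisfy $(a|a')\geq jM$. We have just seen that this forces $j>k$. The point $a_j$ from \eqref{eq:approx} has $d(a_j(jM),B')\leq3E$, so $S^+(B')$ meets $H_j$. Since the other sets added to $H_{j-1}$ are disjoint from $S^+(B')$, we conclude that $S^+(B')\subset H(B)$. In particular, $H(B)$ contains $H(B')$, as well as every point $c$ with $(c|a')\geq jM$. Taking $a=a'$ gives (4). Taking $a,a'\in A$ shows that two shadows of the same color and height at most $t$ cannot both cut $A$, which gives (5).
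\end{proof}

\begin{lemma}\label{lem:count}
The following hold in each $\C(U)$:
\begin{enumerate}
\item A set of diameter at most $4E$ is cut by at most $2m$ shadows.
\item At most $3m$ shadows of height at most $(a|b)+M$ separate $a$ from $b$.
\item At least $(|a|-(a|b))/M-2$ shadows contain $a$ and not $b$. Hence at least $d(a,b)/M-4$ shadows separate $a$ from $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $t$ be the infimum of the Gromov products of points of the set. All of its points have height at most $t+8E$, and $(t,t+8E]$ contains at most one multiple of $M$. Now apply items (3) and (5) of Proposition \ref{prop:shadows}. The same two items give (2). For (3), each multiple of $M$ in $((a|b)+M,|a|]$ is the height of a shadow containing $a$, and that shadow cannot contain $b$.
\end{proof}

\section{Stabilizing the projections}\label{sec:stable}

In this section, we define the maps $\sigma_U$ and the walls of $\X$, and prove Theorem \ref{thmi:stable}.

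\subsection{Walls and guides}

Well-order the set of all shadows, in all domains, so that shadows in domains of lower level come first. We define $\sigma_U$ by downward induction on the level of $U$.

Once $\sigma_W$ is defined, a \emph{wall} with domain $W$ is a shadow $p$ in $\C(W)$ whose \emph{half-space} $\X_p=\sigma_W^{-1}(p)$ is nonempty. We fix a point $x_p\in\X_p$ for each wall, and say that $p$ contains, meets, or cuts something when $\X_p$ does.

\begin{definition}
A wall $p$ with domain $W$ is a \emph{guide} for $U$ if
$$U\pnest W,\qquad|\rho^U_W|\geq4E,\qquad|\rho^U_W|+M\leq h(p)<|\rho^U_W|+2M.$$
If some guide for $U$ contains $x$, we set $\sigma_U(x)=\pi_U(x_p)$, where $p$ is the first such guide. Otherwise we set $\sigma_U(x)=\pi_U(x)$.
\end{definition}

\begin{lemma}\label{lem:close}
We have $d(\sigma_U(x),\pi_U(x))\leq E$ for all $U$ and $x$. If $p$ is a wall with domain $U$ and $x,y\in\X_p$, then
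\begin{equation}\label{eq:wall}
|x|_U\geq h(p)-E\qquad\text{and}\qquad(x|y)_U\geq h(p)-M+18E.
\end{equation}
\end{lemma}

\begin{proof}
For each domain, the first assertion implies the second by Proposition \ref{prop:shadows}(1). Suppose both hold at higher levels, and let $p$ be a guide for $U$ with domain $W$ which contains $x$. Then $(x|x_p)_W\geq|\rho^U_W|+18E$, so $d_U(x,x_p)<E$ by Lemma \ref{lem:bgi}(1).
\end{proof}

Note that the errors do not accumulate as we go down the levels. The next lemma says that guides are usually available.

\begin{lemma}\label{lem:guides}
Let $P=P(4M)$ and $x\in\X$. Among the domains $U$ with $|x|_U\geq3E$:
\begin{enumerate}
\item At most $P$ have no guide containing $x$.
\item Given $W$ and an interval $I$ of length less than $8M$, at most $P$ satisfy all of the following: $U\pnest W$, $|\rho^U_W|\in I$, and no guide for $U$ whose domain is properly nested in $W$ contains $x$.
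\end{enumerate}
\end{lemma}

\begin{proof}
If there are more than $P$, apply Lemma \ref{lem:spread} with $s=4M$, taking $W=S$ in case (1). We obtain $W'$ and $V_1,V_2,V_3$. In case (2) we have $W'\neq W$, because $I$ is too short. Put $r=|\rho^{V_2}_{W'}|\geq4M$. By Lemmas \ref{lem:bgi}(3) and \ref{lem:close},
$$|\sigma_{W'}(x)|\geq|\rho^{V_3}_{W'}|-2E\geq r+2M.$$
So $x$ lies in a wall with domain $W'$ and height in $[r+M,r+2M)$. This is a guide for $V_2$, a contradiction.
\end{proof}

\subsection{Proof of stability}

Say that $U$ is \emph{active} on $A\subset\X$ if $|x|_U\geq3E$ for all $x\in A$. Say that it is \emph{unstable} on $A$ if, in addition, $\sigma_U$ is not constant on $A$. Together with Proposition \ref{prop:asdim} and Lemma \ref{lem:close}, the following proves Theorem \ref{thmi:stable}.

\begin{theorem}\label{thm:stable}
There exists $N$ so that at most $N$ domains are unstable on any $A\subset\X$.
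\end{theorem}

\begin{proof}
We may fix $x_0\in A$. Let $U$ be unstable on $A$. By Lemma \ref{lem:guides}(1), at most $P$ such domains have no guide meeting $A$. For any other, let $p$ be the first guide for $U$ which meets $A$. Let $W$ be the domain of $p$, and say that $U$ is \emph{charged} to $W$.

If $p$ contained $A$, then $\sigma_U$ would equal $\pi_U(x_p)$ on all of $A$. So $p$ cuts $A$, and $\sigma_W$ is not constant on $A$. Put $r=|\rho^U_W|\geq4E$. By Lemma \ref{lem:bgi}(3), all $x,y\in A$ satisfy $|x|_W\geq r-E\geq3E$ and $(x|y)_W\geq r-2E$. In particular, $W$ is unstable on $A$.

We next bound the number of domains charged to a given $W$. Let
$$t=\inf\{(\sigma_W(x)|\sigma_W(y)):x,y\in A\},$$
which does not depend on $U$. We have shown that $t\geq r-4E$. If $h(p)>t$, then $r\in(t-2M,t+4E]$. If $h(p)\leq t$, then $p$ is one of at most $m$ walls, by Proposition \ref{prop:shadows}(5), and $r\in(h(p)-2M,h(p)-M]$. So $r$ lies in one of $m+1$ intervals of length less than $8M$, which depend only on $W$ and $A$. Since $p$ is the first guide meeting $A$, no guide for $U$ whose domain is properly nested in $W$ contains $x_0$. By Lemma \ref{lem:guides}(2), at most $(m+1)P$ domains are charged to $W$.

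Let $N_j$ be the number of unstable domains of level at least $j$. Then $N_j\leq P+(m+1)PN_{j+1}$, and $N_j=0$ for $j>E$. This bounds $N_1$ independently of $A$.
\end{proof}

\section{The cube complex $\Q$}\label{sec:Q}

In this section, we show that the complex dual to our walls is a global model, and prove Theorem \ref{thmi:main}.

\subsection{Distances and medians}

Let $\Phi(x)$ be the set of walls containing $x$. By \eqref{eq:wall}, $\Phi(o)=\emptyset$.

\begin{proposition}\label{prop:embed}
The following hold:
\begin{enumerate}
\item Adjacent points of $\X$ are separated by at most $2mN$ walls, and $\#(\Phi(x)\sd\Phi(y))$ agrees with $d(x,y)$ up to uniform multiplicative and additive errors.
\item At most $9mN$ walls separate $\mu(x,y,z)$ from two or more of $x,y,z$.
\end{enumerate}
\end{proposition}

\begin{proof}
If a wall with domain $U$ separates adjacent points $x,y$, then $|x|_U,|y|_U\geq M-2E$, so $U$ is unstable on $\{x,y\}$. Also $d(\sigma_U(x),\sigma_U(y))\leq3E$. Theorem \ref{thm:stable} and Lemma \ref{lem:count}(1) give the bound $2mN$, and hence the upper bound for arbitrary pairs. If $d_U(x,y)\geq10M$, then by Lemma \ref{lem:count}(3) at least $d_U(x,y)/2M$ walls with domain $U$ separate $x$ from $y$. So (H7) gives the lower bound.

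For (2), let $w=\mu(x,y,z)$, and suppose that $p$ has domain $U$ and separates $w$ from both $x$ and $y$. By (H8) and (H1),
$$\min\{(x|w)_U,(y|w)_U\}\geq(x|y)_U-E,\qquad\max\{(x|w)_U,(y|w)_U\}\geq|w|_U-2E.$$
Combine \eqref{eq:wall} with the first inequality if $p$ contains $x$ and $y$, and with the second if $p$ contains $w$. In either case, after possibly swapping $x$ and $y$, we get $(x|w)_U\geq h(p)-M+17E$. It follows that $U$ is unstable on $\{x,w\}$ and that $h(p)\leq(\sigma_U(x)|\sigma_U(w))+M$. By Theorem \ref{thm:stable} and Lemma \ref{lem:count}(2), at most $3mN$ walls separating $x$ from $w$ have these two properties. The same count applies to $y$ and to $z$.
\end{proof}

\subsection{Dimension}

\begin{proposition}\label{prop:dim}
The walls can be divided into finitely many types so that crossing walls of the same type have orthogonal domains.
\end{proposition}

\begin{proof}
Let $Y_V=\{y:|y|_V\geq M-E\}$, which contains the half-space of every wall with domain $V$. Draw an arrow from $V$ to each $U\neq V$ which is unstable on $Y_V$. At most $N$ arrows leave each domain, so every finite subgraph has a vertex of valence at most $2N$. By induction and compactness, the domains can be colored with $2N+1$ colors so that the two ends of each arrow have different colors.

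Suppose that $p$ and $q$ cross and have transverse domains $U$ and $V$. Applying (H4) to $o$, we may assume that $|\rho^U_V|\leq E$. Applying (H4) to points of $Y_V$ then shows that $\pi_U(Y_V)$ lies within $E$ of $\rho^V_U$. Since $p$ meets $\X_q\subset Y_V$, we get $|y|_U\geq M-3E$ for all $y\in Y_V$. Since $p$ cuts $\X_q$, the domain $U$ is unstable on $Y_V$. Hence $U$ and $V$ have different colors.

Define the type of a wall to be the color of its shadow, together with the color and level of its domain. For crossing walls of the same type, the domains are not transverse by the above, not properly nested as they have the same level, and not equal by Proposition \ref{prop:shadows}(4).
\end{proof}

\subsection{The dual complex}

Let $\Q$ be the cube complex dual to the set of bipartitions $\{\X_p,\X-\X_p\}$. We record a vertex by the set of walls $p$ for which it chooses $\X_p$. Since no $\X_p$ contains $o$, a vertex is precisely a finite set $v$ of walls so that:
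\begin{itemize}
\item $\X_p\cap\X_q\neq\emptyset$ for all $p,q\in v$;
\item if $p\in v$ and $\X_q\supset\X_p$, then $q\in v$.
\end{itemize}
Each $\Phi(x)$ is a vertex, so we have a map $\Phi:\X\to\Q$.

Distinct walls can have the same half-space, in which case they give the same hyperplane. Every half-space cuts some edge of $\X$, so each hyperplane comes from at most $2mN$ walls. Therefore
$$d_\Q(v,w)\leq\#(v\sd w)\leq2mN\,d_\Q(v,w).$$
By Proposition \ref{prop:dim} and (H3), the dimension $D$ of $\Q$ is finite.

\begin{theorem}\label{thm:global}
The map $\Phi:\X\to\Q$ is a quasi-median quasi-isometry.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:embed}, $\Phi$ is a quasi-median quasi-isometric embedding. Let $Z_0=\Phi(\X)$, and let $Z_{j+1}\supset Z_j$ be the set of medians of triples in $Z_j$. By induction, each $Z_j$ lies in a bounded neighborhood of $\Phi(\X)$. We show that every vertex $w$ lies in $Z_{2D+1}$.

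First, any $j\geq2$ half-spaces of $\Q$ containing $w$ have a common point in $Z_{j-2}$. For $j=2$ this is the definition of a vertex. For $j>2$, omit three of the half-spaces one at a time, and take the median of the three points given by induction.

For a vertex $u$, let $\mathcal F(u)$ be the set of hyperplanes adjacent to $w$ which separate $w$ from $u$. It has at most $D$ elements. Choose any $u_0\in Z_0$. Choose $u_1\in Z_{2D}$ on the same side as $w$ of every hyperplane in $\mathcal F(u_0)$, and then $u_2\in Z_{2D}$ on the same side as $w$ of every hyperplane in $\mathcal F(u_0)\cup\mathcal F(u_1)$. The three sets $\mathcal F(u_i)$ are disjoint. So no hyperplane adjacent to $w$ separates it from the median of $u_0,u_1,u_2$, and this median is $w$.
\end{proof}

\begin{remark}
Proposition \ref{prop:dim} also shows that $\Q$ embeds isometrically in a finite product of cube complexes, one for each type, each of dimension at most the rank of $\X$. If the orthogonality graph on $\mathfrak S$ has finite chromatic number, we can refine the types so that the factors are trees. We do not know whether every HHS of bounded geometry has a quasi-median quasi-isometric embedding in a finite product of trees.
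\end{remark}

\subsection{Hulls}

The following proves Theorem \ref{thmi:hulls}(1).

\begin{proposition}\label{prop:hull}
Let $\Phi:\X\to\Q$ be any quasi-median quasi-isometry to a CAT(0) cube complex of finite dimension $D$. If $Y$ is nonempty and $k$-hierarchically quasiconvex, then $\Q_Y$ lies in a neighborhood of $\Phi(Y)$ whose radius depends only on $k$, $D$, and the constants of $\X$ and $\Phi$.
\end{proposition}

\begin{proof}
Let $w\in\Q_Y$ and $y_0\in Y$. List the $j\leq D$ hyperplanes adjacent to $w$ which separate it from $u_0=\Phi(y_0)$. Since $w\in\Q_Y$, there is a point $y_i\in Y$ with $\Phi(y_i)$ on the same side as $w$ of the $i$th hyperplane. Let $u_i$ be the median of $u_{i-1},\Phi(y_i),w$. Any hyperplane separating $u_i$ from $w$ also separates both $u_{i-1}$ and $\Phi(y_i)$ from $w$. So no hyperplane adjacent to $w$ separates it from $u_j$, and $u_j=w$.

Choose $x$ with $\Phi(x)$ uniformly close to $w$. By (H8), $d(\mu(y,y',x),Y)\leq k(k(0)+E)$ for all $y,y'\in Y$. Since $\Phi$ is quasi-median, induction on $i\leq D$ shows that each $u_i$ is uniformly close to $\Phi(Y)$.
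\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:main}]
Proposition \ref{prop:asdim} gives (1)$\Rightarrow$(2), and Theorem \ref{thm:global} gives (2)$\Rightarrow$(3). Proposition \ref{prop:hull} gives (3)$\Rightarrow$(4), as hulls are uniformly hierarchically quasiconvex.

Assume (4), with $L$ an integer. Then every finite subset of $\X$ embeds quasi-isometrically, with uniform constants, in a finite CAT(0) cube complex of dimension at most $L$. The wedge of all such complexes has asymptotic dimension at most $L$ by Wright's theorem. So for each $r$ there exists $b$ with the following property: every finite subset of $\X$ can be colored with $L+1$ colors so that each monochromatic sequence with steps at most $r$ has diameter at most $b$. By compactness, $\X$ itself has such a coloring. Hence $\X$ has asymptotic dimension at most $L$.
\end{proof}

\section{Locally finite models}\label{sec:lf}

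In this section, $\X$ is a graph of bounded valence. Proposition \ref{prop:asdim} applies, so we have the complex $\Q$. We make it uniformly locally finite by keeping only those walls whose height can be gained over a short distance in $\X$.

Fix an integer $c\geq2mN$ so that each vertex $w$ has $\#(w\sd\Phi(x))\leq c$ for some $x$. Set
$$c'=2c+2cD,\qquad c_1=(m+c'+1)M,\qquad K=c_1+2M.$$

\begin{definition}
A wall $p$ with domain $U$ is \emph{$R$-tight} if there exist $a_p\in\X$ and $b_p\in\X_p$ with $d(a_p,b_p)\leq R$ and $|a_p|_U\leq h(p)-K$. In particular, $h(p)\geq K$.
\end{definition}

\begin{lemma}\label{lem:enough}
There exist $\ell$ and $R$ so that, whenever $u\subset u'$ are vertices with $d_\Q(u,u')=\ell$, the set $u'-u$ contains an $R$-tight wall.
\end{lemma}

\begin{proof}
Choose $a,b$ with $\#(u\sd\Phi(a))\leq c$ and $\#(u'\sd\Phi(b))\leq c$. At most $2c$ walls contain $a$ and not $b$. So Lemma \ref{lem:count}(3) gives $|a|_U-(a|b)_U\leq(2c+3)M$ for every $U$. By Theorem \ref{thm:global} and (H7), we can choose $\ell$ so large that some $U$ has $d_U(a,b)\geq K+3(2c+3)M$. Then choose $R$, depending on $\ell$, so that $d(a,b)\leq R$. We have
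$$|b|_U-|a|_U=d_U(a,b)-2\big(|a|_U-(a|b)_U\big)\geq K+(2c+3)M.$$
Hence more than $2c$ walls with domain $U$ contain $b$ and have height at least $|a|_U+K$. They are all $R$-tight and none contains $a$. All but at most $2c$ of them lie in $u'-u$.
\end{proof}

Fix this $R$ and call these walls \emph{tight}. For $y\in\X$, call a vertex $w$ \emph{near $y$} if $\#(w\sd\Phi(y))\leq2c$. Let $\mathcal N(y)$ be the union of the sets $w\sd\Phi(y)$ over all vertices $w$ near $y$.

\begin{lemma}\label{lem:few}
The number of tight walls in $\mathcal N(y)$ is bounded independently of $y$.
\end{lemma}

\begin{proof}
Let $e\subset\Phi(y)$ be the intersection of all vertices near $y$. The set $\Phi(y)-e$ contains no $2c+1$ walls with pairwise nested half-spaces, since a vertex omitting the largest would omit them all. Among walls of $\Phi(y)$, any two which are not nested cross. So Dilworth's theorem gives $\#(\Phi(y)-e)\leq2cD$. This bounds the number of walls in $\mathcal N(y)\cap\Phi(y)$, and shows that $\#(w-e)\leq c'$ for every $w$ near $y$.

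It remains to count tight walls $p\in w-\Phi(y)$ with $w$ near $y$. Let $U$ be the domain of $p$. For each of the heights $M,2M,\dots,h(p)-M$, choose a wall with domain $U$ containing $x_p$. By Proposition \ref{prop:shadows}(1) and (5), all but $m$ of these contain $\X_p$, and so lie in $w$. Thus all but $m+c'$ of them lie in $e$. Since $h(p)\geq K$, the set $e$ contains a wall with domain $U$. If $q=q(U)$ is one of greatest height, then
\begin{equation}\label{eq:top}
h(p)\leq h(q)+c_1.
\end{equation}
Note also that $p$ cuts $\X_{q'}$ for every $q'\in e$. Indeed, $p$ meets $\X_{q'}$ because $p,q'\in w$, while $y\in\X_{q'}-\X_p$.

\underline{Counting domains}: The minimal half-spaces of walls in $e$ pairwise cross, so there are at most $D$ of them. One of them lies in $\X_q$. Then $U$ is active on it and $p$ cuts it, so $U$ is unstable on it. By Theorem \ref{thm:stable}, there are at most $DN$ possibilities for $U$.

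\underline{Counting walls in one domain}: Fix $U$ and write $h=h(q)$. As $p$ cuts $\X_q$, Proposition \ref{prop:shadows}(5) leaves at most $m$ possibilities for $p$ with $h(p)<h$. Let $p,p'$ be two of the remaining walls. Both meet $\X_q$, so \eqref{eq:wall} and (H1) give $(b_p|b_{p'})_U\geq h-M+16E$. By \eqref{eq:top} and tightness, $|a_p|_U,|a_{p'}|_U\leq h-2M$. Hence $|b_p|_U,|b_{p'}|_U\leq h-2M+ER$, and so $d_U(b_p,b_{p'})\leq2ER$.

Now let $V\pnest U$. If $|\rho^V_U|\leq h-M$, then $d_V(b_p,b_{p'})<E$ by Lemma \ref{lem:bgi}(1). Otherwise $d_V(a_p,a_{p'})<E$ by Lemma \ref{lem:bgi}(2), so $d_V(b_p,b_{p'})\leq E+2ER$. By (H9) and (H7), the points $b_p^U$ and $b_{p'}^U$ are uniformly close in $\X$. Bounded valence leaves boundedly many possibilities for $b_p^U$. Each possibility confines $\sigma_U(b_p)$ to a ball of radius $2E$, which meets at most $m$ shadows of each height. By \eqref{eq:top}, there are boundedly many heights.
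\end{proof}

\begin{proposition}\label{prop:lf}
Let $\Q'$ be the complex dual to the tight walls. Then $\Q'$ is uniformly locally finite, and the natural map $\Phi':\X\to\Q'$ is a quasi-median quasi-isometry.
\end{proposition}

\begin{proof}
Forgetting the other walls gives a restriction quotient $\Q\to\Q'$ \cite[Section 2.3]{CS11}. It is $1$-Lipschitz, preserves medians, and is surjective on vertices and edges. Any two vertices $v,w\in\Q$ are joined by a geodesic which decreases from $v$ to $v\cap w$ and then increases to $w$. By Lemma \ref{lem:enough}, the distance between their images is at least $d_\Q(v,w)/\ell-2$. So the quotient is a quasi-isometry, which proves the statement about $\Phi'$.

Let $v'$ be a vertex of $\Q'$. An edge at $v'$ lifts to an edge of $\Q$ with an endpoint $w$ mapping to $v'$. Choose $y$ with $\#(w\sd\Phi(y))\leq c$. Both endpoints of the lifted edge are near $y$, so the original edge is dual to a tight wall in $\mathcal N(y)$. Since $\Phi'(y)$ is within $c$ of $v'$, there are boundedly many possibilities for $y$. Distinct edges at $v'$ are dual to distinct hyperplanes, so Lemma \ref{lem:few} bounds the valence of $v'$.
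\end{proof}

\section{Simplicial and hierarchical boundaries}\label{sec:boundary}

In this section, we complete the proofs of Theorems \ref{thmi:hulls} and \ref{thmi:lf}. We no longer assume bounded geometry. ``Almost all'' means all but finitely many. Each hyperplane comes from finitely many walls, so we may pass freely between sets of walls and sets of hyperplanes.

\subsection{UBSes}

We recall Hagen's definitions \cite{Hag13}. A \emph{UBS} is an infinite set $\V$ of hyperplanes which is:
\begin{itemize}
\item \emph{inseparable}: a hyperplane separating two members of $\V$ is in $\V$;
\item \emph{unidirectional}: no member of $\V$ has infinitely many members in each of its half-spaces;
\item without \emph{facing triples}: there are no three disjoint members none of which separates the other two.
\end{itemize}
The simplices of $\simp\Q$ are the UBSes up to finite symmetric difference, and the face relation is containment up to a finite set. The hyperplanes crossed by a combinatorial geodesic ray form a UBS \cite[Lemma 3.3]{Hag13}. The boundary is \emph{fully visible} if every simplex is represented by such a ray.

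\subsection{The walls associated to a boundary point}

For $\xi\in\partial\C(U)$, set
$$A_\xi(t)=\{x\in\X:(\pi_U(x)|\xi)\geq t\},\qquad\V_\xi=\{p:A_\xi(t)\subset\X_p\text{ for some }t\}.$$
The sets $A_\xi(t)$ are nonempty, decrease with $t$, and have empty intersection. Any $x,y\in A_\xi(t)$ satisfy $(x|y)_U\geq t-E$.

If $p$ has domain $V\sqsubseteq U$, its \emph{position} $\tau(p)$ in $U$ is $h(p)$ when $V=U$, and $|\rho^V_U|$ otherwise. By \eqref{eq:wall} and Lemma \ref{lem:bgi}(3),
\begin{equation}\label{eq:position}
(x|y)_U\geq\tau(p)-M\quad\text{for all }x,y\in\X_p.
\end{equation}

\begin{lemma}\label{lem:Vxi}
Let $\xi\in\partial\C(U)$.
\begin{enumerate}
\item $\V_\xi$ is infinite.
\item For each $t$, almost all $p\in\V_\xi$ have domain nested in $U$ and satisfy $\X_p\subset A_\xi(t)$. In particular, $\V_\xi$ is countable, and for each $p\in\V_\xi$ almost all $q\in\V_\xi$ satisfy $\X_q\subsetneq\X_p$.
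\item Only finitely many walls with domain nested in $U$ cut $A_\xi(t)$ for every $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pick $x\in A_\xi(t)$. For each multiple of $M$ up to $t-3E$, there is a wall of that height with domain $U$ containing $x$. By Proposition \ref{prop:shadows}(5), all but $m$ of them contain $A_\xi(t)$. Now let $t\to\infty$.

For (2), note that each $p\in\V_\xi$ meets every $A_\xi(t)$. By \eqref{eq:position} and (H1), it suffices to show that, for each $s$, finitely many $p\in\V_\xi$ have domain not nested in $U$ or have position at most $s$. Using (H9), choose points $x_n\in A_\xi(n)$ of the form $y^U$, and fix $n_0>s+2E$. Let $p$ be such a wall, with domain $V$. It contains $x_n$ for all large $n$. If $V\neq U$, then $d_V(x_n,x_{n_0})\leq E$ for large $n$, by (H9) or Lemma \ref{lem:bgi}(1). Hence $|x_{n_0}|_V\geq h(p)-2E\geq E$. By (H7), this leaves finitely many domains and heights. If $V=U$, then $h(p)\leq s$. Finally, any finitely many walls of $\V_\xi$ have a common point, so at most $m$ of them share a domain and a height.

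For (3), take finitely many such walls, and choose $t$ to exceed their positions by more than $3E$. At most $m$ of them have domain $U$, by Proposition \ref{prop:shadows}(5). If one has domain $V\pnest U$, then $\pi_V(A_\xi(t))$ has diameter at most $E$ by Lemma \ref{lem:bgi}(1). By \eqref{eq:wall}, $V$ is then active, and so unstable, on $A_\xi(t)$. Theorem \ref{thm:stable} and Lemma \ref{lem:count}(1) bound the total number of walls by $m+2mN$.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $\xi\in\partial\C(U)$ and $\eta\in\partial\C(V)$ be distinct. Then $\V_\xi\cap\V_\eta$ is finite. If $U$ and $V$ are not orthogonal, then $A_\xi(t)\cap A_\eta(t)=\emptyset$ for large $t$.
\end{lemma}

\begin{proof}
The second assertion follows from (H1) if $U=V$, and from (H4) if $U\pitchfork V$. If $V\pnest U$, it holds because $\pi_V(A_\xi(t))$ is bounded for large $t$, by Lemma \ref{lem:bgi}(1). The first assertion now follows from Lemma \ref{lem:Vxi}(2), using (H3) when $U\perp V$.
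\end{proof}

\begin{lemma}\label{lem:chain}
If $\X_{p_1}\supsetneq\X_{p_2}\supsetneq\cdots$, then some $\V_\xi$ contains infinitely many of the $p_i$.
\end{lemma}

\begin{proof}
Let $V_i$ be the domain of $p_i$. Choose $U$ of minimal level so that $V_i\sqsubseteq U$ for infinitely many $i$, and pass to this subsequence. We claim that the positions $\tau(p_i)$ in $U$ are unbounded. If $V_i=U$ infinitely often, this holds because no point lies in more than $m$ walls with the same domain and height.

Otherwise we may assume that $V_i\pnest U$ for all $i$. Suppose that all positions are at most $s$. Call $W$ an \emph{ancestor} of $V_i$ if $V_i\pnest W\pnest U$ and $|\rho^{V_i}_W|\geq2E$. An ancestor has $|x_{p_i}|_W\geq E$ by Lemma \ref{lem:bgi}(3), so each $V_i$ has finitely many. By the choice of $U$, each $W\pnest U$ contains $V_i$ for only finitely many $i$. So we can pass to a subsequence in which the $V_i$ are distinct and no two share an ancestor. For $n>P(s+2E)$, apply Lemma \ref{lem:spread} to $x_{p_n}$ and $V_1,\dots,V_n$ inside $U$. The resulting domain $W'$ is not $U$, since all positions are at most $s$. So it is an ancestor of two of the $V_i$. This contradiction proves the claim.

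Pass to a subsequence with $\tau(p_i)\to\infty$. By \eqref{eq:position}, $(x_{p_i}|x_{p_j})_U\geq\tau(p_i)-M$ for $j\geq i$. So $\pi_U(x_{p_j})$ converges to some $\xi\in\partial\C(U)$, and each $p_i$ meets every $A_\xi(t)$. By Lemma \ref{lem:Vxi}(3), almost all $p_i$ lie in $\V_\xi$.
\end{proof}

\subsection{The isomorphism}

\begin{proof}[Proof of Theorem \ref{thmi:hulls}]
We have already proved (1). For a simplex $\Sigma$ of $\partial\X$, let $\V_\Sigma$ be the union of the $\V_\xi$ over its vertices.

\underline{Each $\V_\Sigma$ is a visible UBS}: The half-spaces of $\V_\Sigma$ pairwise intersect, by (H9). If $p\in\V_\Sigma$ and $\X_q\supset\X_p$, then $q\in\V_\Sigma$, and there are finitely many such $q$ since they all lie in $\Phi(x_p)$. So we can enumerate the countably many distinct half-spaces of $\V_\Sigma$ with each one listed after all those containing it. The initial segments are vertices of $\Q$, and they form a geodesic ray $\gamma_\Sigma$ which crosses exactly $\V_\Sigma$. By Lemmas \ref{lem:Vxi}(1) and \ref{lem:disjoint}, almost all of $\V_\Sigma$ lies in $\V_{\Sigma'}$ if and only if $\Sigma\subset\Sigma'$.

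\underline{Every UBS arises in this way}: Let $\V$ be a UBS, and let $\Sigma$ be the set of $\xi$ for which $\V\cap\V_\xi$ is infinite. For $\xi\in\Sigma$, fix $p\in\V\cap\V_\xi$. By Lemma \ref{lem:Vxi}(2), almost all $q\in\V_\xi$ satisfy $\X_{q'}\subsetneq\X_q\subsetneq\X_p$ for some $q'\in\V\cap\V_\xi$. By inseparability, almost all of $\V_\xi$ lies in $\V$.

Suppose that distinct $\xi,\eta\in\Sigma$ have non-orthogonal domains. Choose $t$ with $A_\xi(t)\cap A_\eta(t)=\emptyset$, and $p\in\V\cap\V_\xi$ with $\X_p\subset A_\xi(t)$. Infinitely many members of $\V$ have half-spaces inside $\X_p$, and infinitely many have half-spaces inside $A_\eta(t)$. This contradicts unidirectionality. So $\Sigma$ is a simplex or is empty.

Suppose that $\V-\V_\Sigma$ is infinite. It contains no infinite pairwise crossing family. It contains no three walls with pairwise disjoint half-spaces, as these would form a facing triple. By Ramsey's theorem it contains an infinite nested family, which we can order as a descending chain since each half-space lies in finitely many others. By Lemma \ref{lem:chain}, some $\V_\xi$ contains infinitely many of its terms. Then $\xi\in\Sigma$, which is a contradiction. Hence $\V\sd\V_\Sigma$ is finite, and in particular $\Sigma\neq\emptyset$.

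Thus $\Sigma\mapsto\V_\Sigma$ is an isomorphism of face posets. So $\simp\Q\cong\partial\X$, and $\simp\Q$ is fully visible.

\underline{Subsets}: The hyperplanes of $\Q_Y$ are those which cut $Y$. Since $\Q_Y$ is convex, its UBSes are the UBSes of $\Q$ consisting of such hyperplanes. The gate projection of $\gamma_\Sigma$ to $\Q_Y$ is a geodesic, up to repeated vertices, crossing exactly those members of $\V_\Sigma$ which cut $Y$. So $\Sigma$ lies in $\simp\Q_Y$ precisely when almost all of $\V_\Sigma$ cuts $Y$, and it is then visible in $\Q_Y$. By Lemma \ref{lem:Vxi}, almost all of $\V_\xi$ cuts $Y$ if and only if $Y$ meets every $A_\xi(t)$, that is, if and only if $\xi\in\partial Y$. This proves (2).

\underline{Rays}: Let $\gamma$ and $x_n$ be as in (3), with $\#(\gamma(n)\sd\Phi(x_n))\leq C$ for all $n$. Each wall is eventually in $\gamma(n)$ or eventually out of it. The set $\gamma(\infty)$ of walls which are eventually in differs from $\V_\Sigma$ by a finite set. If $\xi$ is a vertex of $\Sigma$ and $t$ is given, then $\gamma(\infty)$ has $C+1$ walls with half-spaces in $A_\xi(t)$. For large $n$, one of them contains $x_n$. So $\pi_U(x_n)\to\xi$. Conversely, if $\pi_U(x_n)\to\xi$, then each wall of $\V_\xi$ contains $x_n$ for large $n$. So at most $C$ of these walls lie outside $\gamma(\infty)$, and $\xi$ is a vertex of $\Sigma$.
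\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:lf}]
We use the complex $\Q'$ of Proposition \ref{prop:lf}. Item (1) of Theorem \ref{thmi:hulls} holds for $\Q'$ by Proposition \ref{prop:hull}. Applying Lemma \ref{lem:enough} along the ray $\gamma_{\{\xi\}}$ shows that each $\V_\xi$ contains infinitely many tight walls. The remaining conclusions of Lemmas \ref{lem:Vxi}, \ref{lem:disjoint}, and \ref{lem:chain} pass to any subfamily of walls. So the preceding proof applies to $\Q'$, with each $\V_\xi$ replaced by its set of tight walls.
\end{proof}

\end{document}
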